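# Weak local interactions do not change the scaling limit of random quadrangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar quadrangulations with $n$ faces, weighted by an arbitrary bounded interaction of finite range. The interaction may depend on the local geometry and on spins carried by the faces. We prove that, for small coupling, the graph metric rescaled by $n^{-1/4}$ converges to a multiple of the Brownian sphere in the Gromov–Hausdorff–Prokhorov sense. The allowed couplings depend only on the range, and no exact solvability is assumed. The result covers the Ising, Potts and $O(N)$ models at high temperature, as well as weights on vertex degrees.

## 1. Introduction

### 1.1. Motivation

Bettinelli [5] showed that every scaling limit of uniform bipartite quadrangulations of a given genus has the topology of the underlying surface. He also conjectured that the limit is unique, and that all reasonable classes of random maps share it. Uniqueness was proved by Le Gall [17] and Miermont [24] in genus $0$, where the limit is called the Brownian sphere, and by Bettinelli and Miermont [6] in higher genus.

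On the sphere, the second conjecture has been confirmed for many classes. They include maps with weighted or prescribed face degrees [17, 22], simple triangulations [1] and cubic planar graphs [3]; see also [26]. These classes are encoded by labeled trees, or reduce to such a class through an exact decomposition. Curien and Le Gall [11] and Lehéricy [19] showed that the limit also survives local changes of the metric, but the law of the map is unchanged in those works.

The prediction from physics is broader: *no* weak short-range interaction should affect the limit. Two basic examples are the Ising model above its critical temperature [15] and maps in which both vertex and face degrees are weighted [16]. No encoding by labeled trees that records distances is known for such models. Malyshev [20] obtained the asymptotics of the partition function for triangulations with spins at high temperature, and a local limit is known for Ising triangulations [4]. To our knowledge, convergence to the Brownian sphere has remained open. We prove it here for all interactions of finite range.

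### 1.2. Main results

Let $\mathcal Q_n$ be the set of rooted planar quadrangulations with $n$ faces, and fix $R\ge1$. Given an oriented edge $e$, consider the edges incident to a face at dual distance less than $R$ from the face on the left of $e$. Glue the faces incident to these edges, along these edges only. The result, rooted at $e$, is the *pattern* $B_R(e)$.

Give the faces independent spins with a common law on an arbitrary probability space. An *interaction of range $R$* is a measurable function $\Phi$, with values in $[0,1]$, of a pattern and its spins. For $\beta\in\mathbb R$, the weight of $\mathfrak q\in\mathcal Q_n$ is
$$\Omega(\mathfrak q)=\mathbb E\Big[\exp\Big(\beta\sum_e\Phi(B_R(e))\Big)\Big],$$
where the expectation is over the spins.

**Theorem 1.** *For every $R$ there is $\beta_R>0$ with the following property. Let $\Phi$ be an interaction of range $R$, let $|\beta|\le\beta_R$, and choose $\mathfrak q_n\in\mathcal Q_n$ with probability proportional to $\Omega$. Then there is $\gamma>0$ such that*
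$$\Big(V(\mathfrak q_n),\ \frac{1}{\gamma n^{1/4}}\,d_{\mathfrak q_n},\ \mathrm{unif}\Big)$$
*converges in distribution to the Brownian sphere, in the Gromov–Hausdorff–Prokhorov topology. Moreover, $\sum_{\mathfrak q\in\mathcal Q_n}\Omega(\mathfrak q)\sim C z_c^{-n}n^{-5/2}$ for some $C,z_c>0$.*

For $R=1$, this includes all bounded nearest-neighbor spin systems on the faces at high temperature. Without spins, it includes the weights $\prod_v x_{\deg v}$, where $x_1,\dots,x_R$ are close to $1$ and $x_k=1$ for $k>R$.

We deduce Theorem 1 from a statement that also allows unbounded range. Declare the edges in a set $\omega$ *open* and the others *closed*. Cutting the sphere along the closed edges leaves connected surfaces made of quadrangles, called *clusters*. We write $|\mathfrak c|$ for the number of faces of a cluster. The *trivial* cluster is a single quadrangle with no open edge.

**Theorem 2.** *There is $\theta>0$ with the following property. Let $\kappa$ be a function on clusters that equals $1$ on the trivial cluster and satisfies $0\le\kappa(\mathfrak c)\le\theta^{|\mathfrak c|}$ on all others. Then the conclusions of Theorem 1 hold for*
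$$\Omega(\mathfrak q)=\sum_{\omega}\ \prod_{\mathfrak c}\kappa(\mathfrak c).$$

We treat only genus $0$, and $\gamma$ is not explicit. Some restriction on $\beta$ is expected to be necessary, since critical spin systems belong to other universality classes.

In Section 3, we show that the closed edges contain a giant component, which is a critical Boltzmann map with independently filled faces. The cluster expansion used there is classical, and was applied to random triangulations in [20]. The decomposition is that of Borot's stuffed maps [7].

The fillings create shortcuts. In Section 4, we show that they only multiply distances by a constant. The plan of that section is the one of Curien and Le Gall [11]: a law of large numbers for the distance to a lower level, followed by coalescence of geodesics. Their skeleton decomposition is not available for faces of unbounded degree. We cut a mobile at the first *exact* visits to a level instead, and obtain approximate subadditivity. Section 5 concludes, and Section 6 contains the proofs of two postponed lemmas.

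## 2. Preliminaries

Constants $c,C>0$ may change from line to line. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. We write w.h.p. for "with probability tending to $1$".

### 2.1. Mobiles and Boltzmann maps

A *mobile* is a plane tree whose vertices are alternately white and black. The root $\rho$ is white. White vertices carry integer labels $\ell$, and the label drops by at most $1$ between white corners that are consecutive in the cyclic contour order. By default, $\ell(\rho)=0$.

The *successor* of a white corner is the next white corner with a smaller label, or an extra vertex $v^\bullet$ if there is none. Linking every white corner to its successor gives a bipartite map. A black vertex of degree $k$ yields a face of degree $2k$, whose vertices are its white neighbors and some of their iterated successors. Together with an orientation of the root edge, this is a bijection onto rooted pointed bipartite planar maps [8]. The graph metric $d$ satisfies $d(v,v^\bullet)=\ell(v)-\min\ell+1$.

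Let $q=(q_k)_{k\ge1}$ be nonnegative weights, and set $b_k=\binom{2k-1}{k}$ and $f_q(x)=\sum_k q_kb_kx^k$. Give weight $q_k$ to each face of degree $2k$. The total weight $Z$ of mobiles is the least solution of $Z=1+f_q(Z)$.

Let $W_p$ be the weight of rooted bipartite planar maps with an unweighted root face of degree $2p$. With a distinguished vertex, this weight becomes $\binom{2p}{p}Z^p$. Integration with respect to a weight per vertex gives
$$W_p=\binom{2p}{p}\int_0^Z y^p\,\big(1-f_q'(y)\big)\,dy.\tag{1}$$
These identities also hold for formal series. See [10, 21] for this material.

In the rest of this section, $q_2>0$ and $q$ is *regular critical*: $f_q'(Z)=1$, and the radius of convergence of $f_q$ exceeds $Z$. Let $\mathbb P$ be the normalized law on mobiles. We use the following standard facts [14, 21].

* The white vertices form a critical Galton–Watson tree whose offspring law has exponential tails. Up to translation of labels, the descendants of a white vertex form a fresh mobile of law $\mathbb P$, its *submobile*. Ancestors are always white, and a vertex is its own ancestor.
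* (Many-to-one formula.) The mean number of white vertices in generation $j$ whose ancestral labels lie in a given set is the probability of this set for a random walk of $j$ steps. The walk is centered and irreducible on $\mathbb Z$, and its steps have exponential tails.
* List the white corners, counting the root corner both first and last. Let $k_i$ be the degree of the black child explored just after corner $i$, or $0$ if there is none. The $k_i$ are i.i.d., with $\mathbb P(k_i=0)=1/Z$ and $\mathbb P(k_i=k)=q_kb_kZ^{k-1}$, stopped when $\sum(k_i-1)$ hits $-1$. Each white vertex has exactly one corner with $k_i=0$.

The number of corners exceeds $N$ with probability $O(N^{-1/2})$. A union bound over the first $N=e^{c\Delta}$ corners therefore gives
$$\mathbb P(\text{some face has degree larger than }\Delta)\le Ce^{-c\Delta}.\tag{2}$$

### 2.2. Cutting a mobile at a level

The following notions apply to a mobile, and also to a *forest*, that is, a finite sequence of mobiles whose contours are concatenated and read cyclically.

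Let $\underline\ell(v)$ be the least label of an ancestor of $v$. For $h<0$, let $\mathcal S_h$ be the set of vertices with label at most $h$ and no strict ancestor with label at most $h$. Let $\mathcal G_h$ be the $\sigma$-field generated by the forest *cut at $h$*, in which the strict descendants of $\mathcal S_h$ are removed. Let $\mathcal L_h$ be the set of vertices with label exactly $h$ and no strict ancestor with label exactly $h$.

Given the forest cut at either of these sets, the removed submobiles are independent. Those rooted in $\mathcal L_h$ are moreover identically distributed. For a single mobile, the many-to-one formula gives $\mathbb E|\mathcal S_h|=\mathbb E|\mathcal L_h|=1$.

**Lemma 3.** *Suppose that the level $h<0$ is reached.*

1. *If an edge goes from $v$ to its successor $v'\ne v^\bullet$, then $\underline\ell(v)-1\le\underline\ell(v')\le\underline\ell(v)$. If $\underline\ell(v)>h\ge\underline\ell(v')$, then $v'\in\mathcal S_h$ and $\ell(v')=h$.*
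2. *The edges issued from vertices with $\underline\ell>h$, and the faces whose vertices all satisfy $\underline\ell>h$, are determined by $\mathcal G_h$.*
3. *If no face of the cut forest has degree larger than $\Delta$, then all labels in $\mathcal S_h$ are at least $h-\Delta$. Among any $\Delta$ consecutive vertices of $\mathcal S_h$, one has label $h$.*

*Proof.* If $\ell(v)=\underline\ell(v)$, then $\underline\ell(v')<\underline\ell(v)$. Otherwise, the successor is met no later than the return of the contour to an ancestor with label $\underline\ell(v)$, so that $\underline\ell(v')\le\underline\ell(v)$. Every strict ancestor of $v'$ is an ancestor of $v$ or is visited between the two corners. Its label is thus at least $\underline\ell(v)$. This proves (1).

For (2), a corner with label larger than $h$ finds its successor before the contour enters a removed submobile.

For (3), a vertex of $\mathcal S_h$ with label less than $h$ is immediately preceded, around its black parent, by a sibling in $\mathcal S_h$. Thus $\mathcal S_h$ splits into runs of consecutive siblings, each starting with label $h$. ∎

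### 2.3. Scaling limits

We use Marzouk's theorem in the following form.

**Proposition 4** ([22]). *Consider uniform rooted pointed bipartite planar maps with prescribed face degrees $(2k_f)$. Set $\sigma^2=\sum_f k_f(k_f-1)$, and suppose that $\max_f k_f/\sigma\to0$. Then $(V,(3/2\sigma)^{1/2}d,\mathrm{unif})$ converges to the Brownian sphere in the Gromov–Hausdorff–Prokhorov topology. The labels of the successive corners, divided by $\sigma^{1/2}$ and parametrized by $[0,1]$, form a tight sequence in $C([0,1])$.*

The limit is homeomorphic to the sphere [18], and its volume measure has full support.

The labels of an infinite forest of independent mobiles converge, after rescaling, to the Brownian snake [23]. Applying this to the least label in the first $r^2$ mobiles gives
$$u(r):=\mathbb P(\min\ell\le-r)\sim Cr^{-2}.\tag{3}$$

**Lemma 5.** *Let $1\le\Delta\le s/8$, and consider a mobile whose root label lies in $[h-\Delta,h]$. With probability at least $1-C\Delta s^{-3}$, every vertex with label at most $h-s/2$ has, on its ancestral line, a vertex with label $h$ or a face of degree larger than $\Delta$.*

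*Proof.* The potential kernel of the many-to-one walk is of order $|x|$ and is harmonic off $0$ [25]. By optional stopping, the walk goes below $h-s/4$ before hitting $h$ with probability at most $C\Delta/s$. This bounds the mean number of vertices of $\mathcal S_{h-s/4}$ with no ancestor of label $h$. If no large face intervenes, such a vertex has label at least $h-3s/8$. It then has a descendant with label at most $h-s/2$ with probability at most $u(s/8)$. ∎

## 3. The core of a weighted quadrangulation

### 3.1. Reduction to cluster weights

*Proof of Theorem 1, assuming Theorem 2.* Replacing $\Phi$ by $1-\Phi$ if needed, we may assume $0\le\beta\le\log2$. Expand
$$\exp\Big(\beta\sum_e\Phi(B_R(e))\Big)=\sum_S\ \prod_{e\in S}\big(e^{\beta\Phi(B_R(e))}-1\big),$$
where $S$ ranges over sets of oriented edges. Declare open the edges glued in the patterns $B_R(e)$, $e\in S$. Each of these patterns lies in one cluster, and different clusters have independent spins.

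An oriented edge $e$ of a cluster can belong to $S$ only if all sides of the faces at distance less than $R$ from it, within the cluster, are open. In that case, $B_R(e)$ can be read from the cluster. For fixed $\omega$, the sum over $S$ therefore factorizes as $\prod\kappa(\mathfrak c)$, with $\kappa\ge0$ and $\kappa=1$ on the trivial cluster.

A pattern has at most $K=4^{R+1}$ faces, and every face of a nontrivial cluster belongs to a pattern. Hence $\kappa(\mathfrak c)\le16^{|\mathfrak c|}(e^\beta-1)^{|\mathfrak c|/K}$, which is at most $\theta^{|\mathfrak c|}$ for small $\beta$. ∎

From now on, we work in the setting of Theorem 2, with $\theta$ small.

### 3.2. Generating functions

A *component* is a connected component, with at least one edge, of the graph of closed edges. It is a bipartite planar map. Each boundary cycle of a cluster is glued to one face of one component. Since the surface is a sphere, clusters and components form a tree $\mathcal T$, whose edges are these cycles.

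The part of $(\mathfrak q,\omega)$ lying in a face of a component is the *filling* of this face. It is a quadrangulation with a simple boundary, and its *volume* is its number of quadrangles. It consists of a cluster with a distinguished boundary cycle. Each other boundary cycle is glued to the root face of a bipartite map, whose remaining faces are themselves filled.

Give weight $z$ to each quadrangle and weight $\kappa$ to each cluster. Let $q_k(z)$ be the weight of fillings of a rooted $2k$-gon, and let $Z(z)$ and $W_p(z)$ be the series of Section 2.1 for these face weights. Then
$$q_k=z\mathbf 1_{k=2}+\Psi_k\big(z,(W_p)_p\big),\qquad \Psi_k(z,U)=\sum_{\mathfrak c}\kappa(\mathfrak c)z^{|\mathfrak c|}\prod_jU_{p_j}.\tag{4}$$
The sum is over nontrivial clusters rooted on a boundary cycle of length $2k$, and the $2p_j$ are the lengths of their other boundary cycles.

**Proposition 6.** *The series $Z$ has a radius of convergence $z_c>0$, with $Z(z_c)\le3$, and $q(z_c)$ is regular critical. Write $F[n]=z_c^n[z^n]F(z)$. Then, for $n\ge1$,*
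$$Z[n]\sim cn^{-3/2},\qquad q_k[n]\le C\,20^{-k}n^{-5/2},\qquad W_p[n]\le C\,16^pn^{-5/2}.$$

*Proof.* The idea is to treat $Z$ as an independent variable $x$. Everything is then analytic, and only a small perturbation of the equation $x=1+3zx^2$ remains.

Set $\|q\|=\sum_k20^k|q_k|$ and $\delta_2=(\mathbf 1_{k=2})_k$. Let $W_p(q,x)$ be the right-hand side of (1) with $Z$ replaced by $x$. On the domain $|z|<0.1$, $|x|<4$, $\|q-z\delta_2\|<1$, we have $|W_p(q,x)|\le C16^p$.

There are at most $C^m$ rooted clusters with $m$ faces, since capping their boundaries gives planar maps with at most $4m$ edges. Their total boundary length is at most $4m$. It follows that $\Psi(z,W(q,x))$ is holomorphic on this domain, with norm $O(\theta)$. By Cauchy's estimates, it is an $O(\theta)$-contraction in $q$ on the ball of radius $1/2$ around $z\delta_2$.

Equation (4) therefore has a holomorphic solution $q(z,x)=z\delta_2+O(\theta)$, and
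$$G(z,x):=1+f_{q(z,x)}(x)-x=1+3zx^2-x+O(\theta).$$
For $\theta=0$, the relevant root of $G$ is $2/(1+\sqrt{1-12z})$. It has modulus at most $2$, and it is simple unless $z=1/12$. Away from $1/12$, it persists by Rouché's theorem. Near $(1/12,2)$, the function $G$ has two roots in $x$. Their discriminant is holomorphic and close to the unperturbed one, so it has a single zero $z_c$, which is simple and real.

We obtain a root $Z(z)$ that is holomorphic in $\{|z|<0.09\}\setminus[z_c,0.09)$. Near $z_c$, it is a holomorphic function of $\sqrt{1-z/z_c}$ with nonzero linear term. The system formed by (1), (4) and $Z=1+f_q(Z)$ has a unique formal solution, because $\Psi$ carries a factor $z$. Thus $Z(z)$ and $q(z,Z(z))$ are the combinatorial series.

Next, $\partial_xW_p(q,x)=(1-f_q'(x))\binom{2p}{p}x^p$. Differentiating (4) gives $\partial_xq=(1-f_q'(x))\,O(\theta)$, and then
$$\partial_xG=-(1-f_q'(x))(1+O(\theta)).$$
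At $(z_c,Z(z_c))$ the root is double, so $f_q'(Z)=1$. The radius of $f_q$ is at least $5$, so $q(z_c)$ is regular critical.

At the same point, the $x$-derivatives of $q$ and of $W_p$ vanish. The expansions of $20^kq_k(z)$ and $16^{-p}W_p(z)$ at $z_c$ thus have no square-root term, and these functions are bounded uniformly in $k$ and $p$. The estimates follow from the transfer theorems [13, Chapter VI]. ∎

### 3.3. The core

Fix $z=z_c$ and $q=q(z_c)$. Under $\mathbb P$, we now give the faces independent fillings, with probabilities proportional to their weights. The $\sigma$-field $\mathcal G_h$ includes the fillings of the faces of the cut forest.

Let $\mathrm{vol}$ be the total volume, and set $\mathbb P_n=\mathbb P(\,\cdot\mid\mathrm{vol}=n)$. Let $a_i$ be the volume of the filling attached to corner $i$, with $a_i=0$ if $k_i=0$. The pairs $(k_i,a_i)$ are i.i.d. up to the stopping time of Section 2.1. By Proposition 6,
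$$\mathbb P(\mathrm{vol}=n)\sim cn^{-3/2},\qquad\mathbb P(a_1=j)\le Cj^{-5/2}.$$

Let $\mu_n$ give mass $z_c^n\prod\kappa(\mathfrak c)$ to each pair $(\mathfrak q,\omega)$ with $\mathfrak q\in\mathcal Q_n$. A filled mobile encodes such a pair together with a rooted pointed component $\mathfrak m$. If $F\ge0$ does not depend on roots, counting the choices of roots gives
$$\mu_n\Big[\sum_{\mathfrak m}F(\mathfrak q,\omega,\mathfrak m)\Big]=4nZ\ \mathbb E\Big[\frac{F}{|E(\mathfrak m)|\,|V(\mathfrak m)|}\,;\ \mathrm{vol}=n\Big].\tag{5}$$

The next lemma is proved in Section 6.

**Lemma 7.** *Each of the following events has negligible $\mu_n$-mass:*

1. *a cluster has more than $\log^2n$ faces;*
2. *a path in $\mathcal T$ visits more than $\log^2n$ components;*
3. *a component with at most $2n^{0.7}$ edges has diameter larger than $n^{0.2}$.*

A filled mobile of volume $n$ has at most $2n+1$ corners. We call it *regular* if:

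* (R1) $a_i<n^{0.7}$ for all $i$;
* (R2) all its faces have degree at most $\log^2n$;
* (R3) all partial sums of the sequences $a_i$, $k_i$, $k_i(k_i-1)$ and $\mathbf 1_{k_i=0}$ are within $n^{0.9}$ of their means.

By Bernstein's inequality for the truncated variables, the probability that $\mathrm{vol}=n$, (R1) holds and the mobile is not regular is negligible. For regular mobiles, $|E(\mathfrak m)|\,|V(\mathfrak m)|\sim\alpha n^2$ uniformly, for a constant $\alpha>0$.

A *core* is a component all of whose fillings have volume less than $n^{0.7}$. For large $n$ there is at most one. Indeed, given two components, the filling of each that contains the other together cover $\mathfrak q$.

**Proposition 8.** *We have $\mu_n(1)\sim cn^{-5/2}$. Under $\mathbb P_n$, the mobile is regular w.h.p. Under $\mu_n/\mu_n(1)$, a core exists w.h.p. With roots forgotten, the law of $(\mathfrak q,\omega,\mathrm{core})$ is at total variation distance $o(1)$ from $\mathbb P_n$.*

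*Proof.* An edge of $\mathcal T$ splits $\mathfrak q$ into a filling and a filled map with a root face. The mass of the event that, for some edge, both parts have volume at least $n^{0.7}$ is at most
$$4n\sum_k\ \sum_{\substack{i+j=n\\ i,j\ge n^{0.7}}}W_k[i]\,q_k[j]=O(n^{-2.55}).$$
Outside this event, orient each edge of $\mathcal T$ toward its larger side, and take a sink. All branches at the sink have volume less than $n^{0.7}$. If the sink is a cluster, it must have more than $\log^2n$ faces. Otherwise it is a core. So the event $A$ that a core exists satisfies $\mu_n(A^c)=O(n^{-2.55})$.

By (5), up to a negligible term,
$$\mu_n(A)=\frac{4Z+o(1)}{\alpha n}\ \mathbb P\big(\mathrm{vol}=n,\ \text{(R1)}\big)=O(n^{-5/2}).$$
On $A$, every component other than the core has $O(n^{0.7})$ vertices. All components together have at most $2n$ edges. Using (5) again,
$$4nZ\ \mathbb P\big(\mathrm{vol}=n,\ \text{(R1) fails}\big)\le Cn^2\mu_n(A^c)+Cn^{1.7}\mu_n(A)=o(n^{-1/2}).$$
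Hence (R1), and then regularity, holds w.h.p. under $\mathbb P_n$. The remaining claims follow from (5), since the denominator there is asymptotically constant on regular mobiles. ∎

Under $\mathbb P_n$, the map $\mathfrak m$ is uniform given its face degrees. By regularity, Proposition 4 applies to it, with $\sigma^2\sim n\,\mathbb E[k_1(k_1-1)]/\mathbb E[a_1]$.

## 4. Comparison of distances

A *step* is either an edge of $\mathfrak m$, of length $1$, or a crossing of a face between two of its corners. The length of a crossing is the distance between these corners in the filling. Let $d'$ be the resulting metric on $V(\mathfrak m)$. It is the restriction of $d_{\mathfrak q}$.

Let $d_0$ be the graph metric in which two vertices are adjacent when they lie on a common face of $\mathfrak m$. Then $d_0\le d'\le d$.

**Theorem 9.** *There is $\lambda\in(0,1]$ such that, under $\mathbb P_n$,*
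$$n^{-1/4}\max_{v,v'\in V(\mathfrak m)}\big|d'(v,v')-\lambda\,d(v,v')\big|\longrightarrow0\quad\text{in probability.}$$

### 4.1. Preliminary lemmas

We postpone the proof of the first lemma to Section 6.

**Lemma 10.** *There is $C_0\ge1$ such that, outside an event of negligible $\mathbb P_n$-probability, $d\le C_0d_0+\log^{10}n$ on all pairs of vertices.*

The second lemma lets us compute under $\mathbb P$, where submobiles are independent.

**Lemma 11.** *For all $\eta,\varepsilon>0$ there is $K$ such that, for $n$ large, $h<0$ and $B\in\mathcal G_h$,*
$$\mathbb P_n\big(B,\ \min\ell\le h-\eta n^{1/4}\big)\le K\sqrt n\ \mathbb P(B)+\varepsilon.$$

*Proof.* Let $\Sigma_m$ be the total volume of $m$ independent mobiles. The local limit theorem gives $\sup_j\mathbb P(\Sigma_m=j)\le Cm^{-2}$. By exchangeability, for $m\ge2$,
$$j\,\mathbb P(\Sigma_m=j)=m\sum_ii\,\mathbb P(\Sigma_1=i)\,\mathbb P(\Sigma_{m-1}=j-i)\le Cm\Big(m^{-2}\sum_{1\le i\le m^2}i^{-1/2}+m^{-1}\Big)\le C.$$
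The same bound holds for $m=1$. Let $Y$ be the total volume of the submobiles rooted in $\mathcal S_h$. Conditioning on $\mathcal G_h$ gives
$$\mathbb P(B,\ Y\ge\delta n,\ \mathrm{vol}=n)\le C\,\mathbb P(B)/(\delta n).$$

These submobiles have at most $2Y$ nonroot white vertices, since a filling of a $2k$-gon has volume at least $k/2$. Under (R2), if $\min\ell\le h-\eta n^{1/4}$, these vertices include all white vertices within distance $\eta n^{1/4}/2$ of $v^\bullet$. By Proposition 4, for small $\delta$ there are at least $2\delta n$ such vertices, with $\mathbb P_n$-probability at least $1-\varepsilon/2$. Dividing by $\mathbb P(\mathrm{vol}=n)$ finishes the proof. ∎

### 4.2. Descents

For a large integer $r$, set
$$s=s(r)=\lceil r^{0.95}\rceil,\qquad w=w(r)=\lceil r^{2.05}\rceil.$$

Consider a finite sequence of filled mobiles, split by an *origin* into a left and a right part. Here we read the contour linearly, and keep only the edges and faces that are completely drawn. A step is *allowed* if all vertices of its edge or face satisfy
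$$\underline\ell\le-s/2\qquad\text{and}\qquad\ell>-r.$$

An *$r$-descent* is a path of allowed steps that starts at the first corner with label $-s$ to the right of the origin, and ends at a vertex with label at most $-r+s$. Adding mobiles at either end of the sequence preserves all descents.

Take $w$ independent mobiles on each side of the origin. Let $X_r$ be the minimum of $r$ and of the lengths of all $r$-descents, and set $\xi(r)=\mathbb E[X_r]/r$.

We now compare this model with a forest seen from a level $h<0$. Call a white corner *residual* if it lies in no submobile rooted in $\mathcal L_h$. Consider an arc of the contour that starts and ends at boundaries of such submobiles, and contains a vertex of $\mathcal S_h$. Call it *clean* if all its residual corners have labels larger than $h-s/2$.

In a clean arc, deleting the residual corners does not change the successor of a corner with $\underline\ell\le h-s/2$. Indeed, if its label is at most $h-s/2$, no residual corner is low enough to be its successor. Otherwise, its successor lies in the same submobile. We obtain:

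> **(L)** After shifting labels by $-h$, the allowed steps of the sequence of submobiles in a clean arc are exactly the steps of the actual map that are drawn in this arc and whose vertices satisfy $\underline\ell\le h-s/2$ and $\ell>h-r$.

By Lemma 3, a descent stays among the vertices with $\underline\ell>h-r$. The descents in a clean arc are thus determined by $\mathcal G_{h-r}$.

### 4.3. Key lemma

**Lemma 12.** *Let $r^{6/5}\le t\le r^{3/2}$, $J\le t/r$ and $1\le\Delta\le r^{1/100}$, where $r,t,J$ are integers. Consider a forest of independent filled mobiles, a level $h<0$, and a $\mathcal G_h$-measurable vertex $x\in\mathcal S_h$ with label $h$.*

*Whenever the level $h-Jr$ is reached, one can define a path from $x$ to a $\mathcal G_{h-Jr}$-measurable vertex of $\mathcal S_{h-Jr}$ with label $h-Jr$. Moreover, there is $B\in\mathcal G_{h-2t}$, with $\mathbb P(B\mid\mathcal G_h)\le Cr^{-1/10}$, for which the following holds. If $B$ fails, the level $h-2t$ is reached and no face has degree larger than $\Delta$, then:*

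1. *the path has length at most $t\,(\xi(r)+5r^{-1/20})$;*
2. *the vertices of its edges and faces satisfy $\underline\ell\le h$ and $\ell\ge h-Jr$;*
3. *it is drawn in the arc of the contour around $x$ delimited by the nearest corners with label $h-2t$.*

*Proof.* We go down $r$ levels at a time, each time using the best descent in a window around the current vertex.

Set $h_j=h-jr$ and $x_0=x$. Suppose that $x_j\in\mathcal S_{h_j}$ has label $h_j$ and is $\mathcal G_{h_j}$-measurable. Its *window* is the arc spanned by $2w$ submobiles rooted in $\mathcal L_{h_j}$: the $w$ starting with that of $x_j$, and the $w$ preceding ones. We place the origin just before $x_j$.

Call stage $j$ *successful* if $|\mathcal L_{h_j}|\ge2w$ and the window is clean. In that case, let $Y_j$ be the variable $X_r$ computed from the window. Otherwise, or if the level $h_j$ is not reached, set $Y_j=0$.

Success is determined by the forest cut at $\mathcal L_{h_j}$, given which the submobiles are i.i.d. Hence
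$$\mathbb E[Y_j\mid\mathcal G_{h_j}]\le r\,\xi(r).$$
Success is also determined by $\mathcal G_{h_{j+1}}$. To see this, scan the contour from $x_j$ in both directions, and stop at the first residual corner that violates cleanliness. No corner removed by the cut at $h_{j+1}$ is needed. By (L), $Y_j$ is thus $\mathcal G_{h_{j+1}}$-measurable.

If stage $j$ is successful and $Y_j<r$, we follow $s$ successors from the first corner of $x_j$. We then perform a shortest descent, and follow at most $s$ successors to reach label $h_{j+1}$. In all other cases, we follow $r$ successors. By Lemma 3, the endpoint $x_{j+1}$ belongs to $\mathcal S_{h_{j+1}}$ and is $\mathcal G_{h_{j+1}}$-measurable. A successful stage costs at most $Y_j+2s$, and assertion (2) is clear from the construction.

Consider the $(w+1)\Delta$ vertices of $\mathcal S_{h_j}$ on each side of $x_j$, including $x_j$, or all of $\mathcal S_{h_j}$ if there are fewer. Let $N_j$ be the event that one of their submobiles contains either

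* a residual corner with label at most $h_j-s/2$, or
* any corner with label at most $h_j-t$.

Let $H$ be the event that the forest cut at $h-2t$ has no face of degree larger than $\Delta$. By Lemma 5 and (3),
$$\sum_{j<J}\mathbb P(N_j\cap H\mid\mathcal G_h)\le C\,\frac tr\,w\Delta\,\big(\Delta s^{-3}+t^{-2}\big)\le C\Delta^2\big(r^{-0.3}+r^{-0.15}\big)\le Cr^{-1/10}.$$

Suppose that $H$ holds, that no $N_j$ occurs, and that the level $h-2t$ is reached. Since $h_j-t\ge h-2t$, the vertices just considered do not exhaust $\mathcal S_{h_j}$. By Lemma 3(3), their submobiles cover a whole window. So every stage is successful, and no window contains a corner with label $h-2t$. The successor links that we follow cannot pass over such a corner either. This gives (3).

Finally, the martingale $\sum_{j<J}(Y_j-\mathbb E[Y_j\mid\mathcal G_{h_j}])$ has variance at most $Jr^2\le tr$. It exceeds $tr^{-1/20}$ with probability at most $r^{1.1}/t\le r^{-1/10}$. Let $B$ be the union of this event and of the events $N_j\cap H$. Under the stated conditions, the length of the path is at most $Jr\xi(r)+tr^{-1/20}+2sJ$, which proves (1). ∎

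**Proposition 13.** *There is $\lambda\in[0,1]$ such that $\xi(r)\to\lambda$ and $X_r/r\to\lambda$ in probability.*

*Proof.* Let $r^{6/5}\le t\le r^{3/2}$. Apply Lemma 12 to the $2w(t)$ mobiles that define $X_t$, with
$$h=-s(t),\qquad J=\big\lceil(t-2s(t))/r\big\rceil,\qquad\Delta=r^{1/100},$$
and with $x$ the starting vertex of $t$-descents.

By (2) and (3), with probability $1-O(r^{-1/10})$, the event $B$ fails, no face has degree larger than $\Delta$, and each side of the origin reaches the level $-3t$. The path then does not pass over the ends of the sequence, and it is a $t$-descent. Thus
$$\mathbb P\big(X_t/t>\xi(r)+5r^{-1/20}\big)\le Cr^{-1/10}.\tag{6}$$
In particular, $\xi(t)\le\xi(r)+Cr^{-1/20}$.

Any $t\ge r^{6/5}$ is linked to $r$ by a chain of such pairs of scales, and the errors along the chain sum to $O(r^{-1/20})$. Hence $\limsup\xi\le\liminf\xi$, and $\xi$ has a limit $\lambda$.

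By (6), $X_t/t\le\lambda+o(1)$ w.h.p. These variables are bounded and their means tend to $\lambda$, so they converge to $\lambda$ in probability. ∎

### 4.4. Proof of Theorem 9

We first compare $d'(\rho,v^\bullet)$ with $d(\rho,v^\bullet)$. The latter is of order $n^{1/4}$ in $\mathbb P_n$-probability. Throughout, $\Delta=\log^2n$, and we may assume that no face has degree larger than $\Delta$.

**Upper bound.** Fix $\eta>0$, and set $t=\lfloor\eta n^{1/4}\rfloor$, $r=\lfloor t^{3/4}\rfloor$ and $J=\lfloor t/r\rfloor$. Follow successors from $\rho$ to the level $-t$. For $i\ge1$, go from the level $-it$ to the level $-(i+1)t$ by the path of Lemma 12, followed by at most $r$ successors.

The exceptional event $B$ of round $i$ requires the level $-t$ to be reached. Its $\mathbb P$-probability is therefore at most $Cu(t)r^{-1/10}=o(n^{-1/2})$. The number of rounds is tight. By Lemma 11, w.h.p. under $\mathbb P_n$, no exceptional event occurs in a round with $-(i+3)t\ge\min\ell$. Finishing with successors gives
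$$d'(\rho,v^\bullet)\le(\lambda+o(1))\,d(\rho,v^\bullet)+5t.$$
Since $\eta$ is arbitrary, this is the desired upper bound. With Lemma 10, it also shows that $\lambda\ge1/C_0$.

**Lower bound.** A $d'$-geodesic may enter a band of levels at an atypical place. We use coalescence of successor chains to connect this place, at small cost, to one of finitely many prescribed origins.

Fix $\varepsilon\in(0,1/2)$. Call a level $h<0$ *central* if
$$\varepsilon n^{1/4}\le|h|\le d(\rho,v^\bullet)-\varepsilon n^{1/4}.$$
By Lemma 3(1), the set $\Gamma_h$ of vertices of $\mathcal S_h$ with label $h$ separates $\rho$ from $v^\bullet$.

We can choose $\eta\in(0,\varepsilon/4)$ so that, for large $n$ and with probability at least $1-\varepsilon$,
$$\operatorname{diam}_d(\Gamma_h)>10\,C_0\,\eta n^{1/4}\quad\text{for every central }h.\tag{7}$$
Otherwise, by Proposition 4, a single point would separate two other points of the limiting space with positive probability. This is impossible in a topological sphere: a path avoiding that point can be approximated by discrete paths avoiding its neighborhood.

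Set $r=\lfloor\eta n^{1/4}\rfloor$, $s=s(r)$ and $a=\lceil\varepsilon r\rceil$. Consider a level $h=-ir$. Call a submobile rooted in $\mathcal L_h$ *deep* if it reaches the level $h-a$. Among the gaps between cyclically consecutive submobiles, mark one in every $\lfloor\delta\sqrt n\rfloor$, starting with the first. We claim that the following properties typically hold.

* (a) The whole contour is clean, and $|\mathcal L_h|\le L\sqrt n$.
* (b) There is a mark between any two consecutive deep submobiles.
* (c) No submobile contains two vertices of $\mathcal S_{h-s}$ that both have a descendant with label $h-a$.
* (d) Let $p\ne p'$ be marks. In the sequence obtained by cutting at $p'$ and placing the origin at $p$, every $r$-descent has length at least $(\lambda-\varepsilon)r$.

We bound the $\mathbb P$-probabilities of failure, on the event that the level $h$ is reached. That event has probability $O(n^{-1/2})$.

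For (a), Lemma 5 and $\mathbb E|\mathcal S_h|=\mathbb E|\mathcal L_h|=1$ give the bound $C\Delta s^{-3}+1/(L\sqrt n)$.

When (a) holds, (b) fails with conditional probability $O(L\delta n\,u(a)^2)$, which is at most $C_{\varepsilon,\eta}L\delta$.

For (c), consider one mobile. Let $D$ count its vertices in $\mathcal S_{-s}$ that have label at least $-s-\Delta$ and a descendant with label $-a$. Then $\mathbb E D\le u(a-s-\Delta)$, while $\mathbb P(D\ge1)\ge u(a)-Ce^{-c\Delta}$. By (3),
$$\mathbb P(D\ge2)\le\mathbb E D-\mathbb P(D\ge1)=o(n^{-1/2}).$$
We sum this over $\mathcal L_h$.

For (d), there are boundedly many pairs of marks. Since $L\sqrt n\le w(r)$, each of the sequences can be extended by independent mobiles to the one defining $X_r$. By Proposition 13, the conditional probability of failure is $o(1)$.

The total is at most $\big(1/L+C'_{\varepsilon,\eta}L\delta+o(1)\big)n^{-1/2}$. The event that one of (a)–(d) fails belongs to $\mathcal G_{h-r}$. The number of central levels of the form $-ir$ is tight. Choose $L$ large and then $\delta$ small. By Lemma 11, properties (a)–(d) hold at all these levels with $\mathbb P_n$-probability at least $1-\varepsilon$.

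We work on this event, intersected with (7) and with the event of Lemma 10. Take a $d'$-geodesic from $\rho$ to $v^\bullet$ and a central level $h=-ir$. Let $y$ be its first vertex with label at most $h-r+s$. Let $y'$ be the last earlier vertex with $\underline\ell>h-s$. Write $\Lambda_h$ for the length of the portion from $y'$ to $y$. By Lemma 3(1), $\underline\ell(y)>h-r$, so the portions for different levels do not overlap.

The edge or face of the step leaving $y'$ contains a vertex $x\in\mathcal S_{h-s}$ with label $h-s$. Start this step from $x$ instead, at an extra cost of at most $\Delta$. Both $\ell$ and $\underline\ell$ vary by at most $\Delta$ on a face. All steps of the modified portion therefore satisfy the conditions in (L).

By (a) and (c), the successor chain from the first corner of $x$ reaches the label $h-a$ at the first corner with this label in some deep submobile. By (b), the chain from some mark $p$ reaches the same corner. Go down the chain of $p$ from level $h-s$ to level $h-a$, go up the chain of $x$, and then follow the modified portion. This gives a path $\wp$ of length at most $\Lambda_h+2a+\Delta$.

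We claim that $\wp$ has length at least $(\lambda-\varepsilon)r$. We may assume that its length is at most $r$. By Lemma 10, all vertices of its edges and faces are then within $d$-distance $2C_0r$ of its starting point.

Suppose that these vertices meet the chain of every mark. By (b), the chain from any vertex of $\Gamma_h$ has merged with the chain of a mark by level $h-a$. Every vertex of $\Gamma_h$ is then within distance $a+r+2C_0r\le4C_0r$ of the starting point of $\wp$. This contradicts (7).

So the chain of some mark $p'$ is avoided, and necessarily $p'\ne p$. A successor link that passes over $p'$ ends on this chain. Hence $\wp$ is drawn in the sequence cut at $p'$. By (L), it is an $r$-descent from $p$, and (d) proves the claim.

We conclude that $\Lambda_h\ge(\lambda-4\varepsilon)r$ for large $n$. Summing over central levels and letting $\varepsilon\to0$, we obtain together with the upper bound
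$$n^{-1/4}\,\big|d'(\rho,v^\bullet)-\lambda\,d(\rho,v^\bullet)\big|\longrightarrow0\quad\text{in }\mathbb P_n\text{-probability.}\tag{8}$$

**All pairs.** Given the unrooted filled map, the root edge and $v^\bullet$ are independent and uniform. Since $d'\le d$, the function $d'-\lambda d$ is $2$-Lipschitz for $d$ in each variable. By Proposition 4, for each $\varepsilon>0$, the least proportion of vertices in a ball of radius $\varepsilon n^{1/4}$ is bounded away from $0$ in probability. The same then holds for the proportion of edges. A discrepancy of order $n^{1/4}$ at any pair would thus contradict (8). ∎

## 5. Proof of Theorem 2

The asymptotic formula for the partition function is the first assertion of Proposition 8. By the same proposition, it suffices to prove the convergence under $\mathbb P_n$, and we may assume that the mobile is regular and that the events of Lemma 7 do not occur.

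A component inside a filling has at most $2n^{0.7}$ edges. Following the path in $\mathcal T$ toward $\mathfrak m$, we see that every vertex of $\mathfrak q$ is within distance
$$O(n^{0.2}\log^2n)=o(n^{1/4})$$
of the boundary of the face of $\mathfrak m$ that contains it. That face has degree at most $\log^2n$.

It remains to compare the uniform measures on $V(\mathfrak q)$ and $V(\mathfrak m)$. By Euler's formula, a filling of a $2k$-gon with volume $a$ has $a-k+1$ inner vertices. Assign these vertices to the corner at which the filling is attached. Assign each white vertex to its corner with $k_i=0$.

Corner $i$ then receives $a_i-k_i+1$ vertices of $\mathfrak q$ and $\mathbf 1_{k_i=0}$ vertices of $\mathfrak m$. Only $v^\bullet$ is left out. By (R3), the partial sums of both sequences are linear up to $o(n)$. We can therefore couple a uniform vertex of $\mathfrak q$ and a uniform vertex of $\mathfrak m$ so that, w.h.p., their corners $i$ and $j$ satisfy $|i-j|=o(n)$.

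Following successors, the distance between these corners is at most
$$\ell_i+\ell_j-2\min_{[i\wedge j,\,i\vee j]}\ell+2.$$
This is $o(n^{1/4})$ by the tightness of labels in Proposition 4. Thus $(V(\mathfrak q),n^{-1/4}d_{\mathfrak q},\mathrm{unif})$ and $(V(\mathfrak m),n^{-1/4}d',\mathrm{unif})$ are at Gromov–Hausdorff–Prokhorov distance $o(1)$ in probability.

Theorem 9 and Proposition 4 now give the result, with
$$\gamma=\lambda\left(\frac{4\,\mathbb E[k_1(k_1-1)]}{9\,\mathbb E[a_1]}\right)^{1/4}.\qquad∎$$

Without interaction, $\lambda=1$, and this formula gives the usual constant $(8/9)^{1/4}$.

## 6. Remaining proofs

### 6.1. Proof of Lemma 10

We explore $\mathfrak m$ by $d_0$-layers from the root, then walk back through the layers. Consecutive layers are glued with uniform rotations, so the walk meets faces of typical size.

**Peeling.** We recall the peeling process of a pointed Boltzmann map [9, 10]. Open the root edge into a face of degree $2$. At each time, the unexplored part is a hole of perimeter $2P$ containing $v^\bullet$. Given the past, it is filled with a pointed Boltzmann map with that perimeter.

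Peeling an edge of the hole either reveals a face or glues the edge to another one. In the second case, the part that does not contain $v^\bullet$ is filled in. The process stops when $P=0$.

Set $\varphi(p)=4^{-p}\binom{2p}{p}$. The transition from $p$ to $p+i\ge0$ has probability $\nu(i)\varphi(p+i)/\varphi(p)$, for a probability measure $\nu$ on $\mathbb Z$. A face of degree $2k$ is revealed with probability at most $q_k(4Z)^{k-1}$. Gluing to a specified neighboring edge has probability at least $1/(4Z)$.

**Layers.** At the beginning of a layer, call the vertices on the boundary of the hole *old*. A vertex obtained by merging with an old vertex is old. Peel edges incident to old vertices until no old vertex remains on the boundary of the hole.

Let $A_j$ be the part revealed during layer $j$, and let $2P_j$ be the perimeter after it. Let $\tau$ be the layer in which the process stops.

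All faces incident to a vertex of the $j$th hole lie in the $(j-1)$st hole. Hence $\tau-1\le d_0(\rho,v^\bullet)$. Moreover, for $j<\tau$, every edge on the outer boundary of $A_j$ belongs to a face of $A_j$ that has an old vertex.

During a layer, the number of old vertices on the boundary never increases. At each step it decreases with probability at least $1/(4Z)$. Given the past, layer $j$ thus takes at most $CP_{j-1}$ steps on average. Since $q_k(4Z)^k$ decays exponentially,
$$\mathbb E\Big[\sum_{f\text{ revealed by a peeling step of layer }j}\deg(f)^2\ \Big|\ A_1,\dots,A_{j-1}\Big]\le CP_{j-1}.\tag{9}$$

**The walk back.** We work on the event that $\mathfrak m$ has at most $2n$ edges and no face of degree larger than $\Delta=\log^2n$.

The vertex $v^\bullet$ is within distance $\Delta$ of an edge of the inner boundary of $A_\tau$. We choose such an edge as a function of $A_\tau$. Given an edge on the outer boundary of $A_j$, go around its face to an old vertex. Then choose an edge of the inner boundary of $A_j$ at this vertex, as a function of $A_j$ and of the given edge. Let $D_j$ be the degree of the face used. Then
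$$d(\rho,v^\bullet)\le\Delta+2+\sum_{j<\tau}D_j.$$

The law of the content of a hole is invariant under rotation of its boundary. We may therefore regard consecutive layers as glued with independent uniform rotations. Given all the layers, the edges at which the walk enters them are independent and uniform on their outer boundaries.

The joint law of the $(A_j,D_j)$ is consequently unchanged if we generate them in increasing order of $j$, each time choosing a uniform outer edge. By (9), the variables
$$(D_j\wedge\Delta)\,\mathbf 1_{\{P_j\ge P_{j-1}/16\}}$$
have conditional means at most $C$. By Azuma's inequality, outside a negligible event, for every $m\le2n+1$, the sum of the first $m$ of them is at most $(C+1)m+\Delta^4$.

We still have to count the layers with $1\le P_j<P_{j-1}/16$. Each of them contains a downcrossing of an interval $[4^i,4^{i+1}]$, and only $O(\log n)$ such intervals are relevant. The transition probabilities show that $1/\varphi(P)$ is a nonnegative supermartingale. Also, $\varphi(4^{i+1})/\varphi(4^i)\le3/4$. By Dubins' inequality [12], a given interval is upcrossed at least $m$ times with probability at most $(3/4)^m$.

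Outside a negligible event, there are therefore $O(\Delta\log n)$ such layers, each costing at most $\Delta$. We obtain
$$d(\rho,v^\bullet)\le(C+1)\,d_0(\rho,v^\bullet)+\tfrac12\Delta^5.$$

The exceptional event remains negligible under $\mathbb P_n$. Given the unrooted map, the root edge and $v^\bullet$ are uniform. A union bound over their $O(n^2)$ possible positions completes the proof. ∎

### 6.2. Proof of Lemma 7

Configurations with no closed edge have mass at most $|\mathcal Q_n|z_c^n\theta^n$, which is negligible. For the others we use (5), and a union bound over the at most $2n+1$ corners of the mobile.

If a family of fillings of $2k$-gons has weight $y_k$, then a given corner receives a filling from this family with probability
$$\sum_k b_kZ^{k-1}y_k\le\|y\|.$$

**(1)** Every cluster is adjacent to a component. The estimates in the proof of Proposition 6 show that the terms of (4) with $|\mathfrak c|>m$ have total norm at most $C(C\theta)^m$. This is negligible for $m=\log^2n$.

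**(2)** Differentiate (1), using $\partial Z/\partial q_j=b_jZ^j/(1-f_q'(Z))$. This gives the following identity of series with nonnegative coefficients:
$$\frac{\partial W_p}{\partial q_j}=\frac{p}{p+j}\binom{2p}{p}b_jZ^{p+j}.$$
At our weights, its value is at most $16^{p+j}$. Set
$$T_{kj}=\sum_p\frac{\partial\Psi_k}{\partial U_p}\,\frac{\partial W_p}{\partial q_j}.$$
This is the weight of fillings of a $2k$-gon with a marked, unfilled face of degree $2j$ in a component adjacent to their first cluster.

As in Proposition 6, $\sum_k20^kT_{kj}\le C\theta\,16^j$. The operator $T$ thus has norm at most $C\theta<1/2$. Fillings that contain $m$ nested components have weight at most $T^{m-1}y$, where $\|y\|\le C$. Taking one end of the path as the component $\mathfrak m$ in (5) proves the claim.

**(3)** The mobile of such a component has $O(n^{0.7})$ white vertices, and one of them satisfies $|\ell|\ge n^{0.2}/5$.

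A critical Galton–Watson tree with finite offspring variance, conditioned to have $m$ vertices, has height at least $j$ with probability at most $Ce^{-cj^2/m}$ [2]. So we may assume that the height is at most $n^{0.37}$. By the many-to-one formula, the mean number of vertices up to that height with $|\ell|\ge n^{0.2}/5$ is at most $Cn^{0.37}\exp(-cn^{0.03})$. This is negligible. ∎

## References

1. L. Addario-Berry and M. Albenque. The scaling limit of random simple triangulations and random simple quadrangulations. *Ann. Probab.* 45 (2017).
2. L. Addario-Berry, L. Devroye and S. Janson. Sub-Gaussian tail bounds for the width and height of conditioned Galton–Watson trees. *Ann. Probab.* 41 (2013).
3. M. Albenque, É. Fusy and T. Lehéricy. Random cubic planar graphs converge to the Brownian sphere. *Electron. J. Probab.* 28 (2023).
4. M. Albenque, L. Ménard and G. Schaeffer. Local convergence of large random triangulations coupled with an Ising model. *Trans. Amer. Math. Soc.* 374 (2021).
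5. J. Bettinelli. The topology of scaling limits of positive genus random quadrangulations. *Ann. Probab.* 40 (2012).
6. J. Bettinelli and G. Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.
7. G. Borot. Formal multidimensional integrals, stuffed maps, and topological recursion. *Ann. Inst. Henri Poincaré D* 1 (2014).
8. J. Bouttier, P. Di Francesco and E. Guitter. Planar maps as labeled mobiles. *Electron. J. Combin.* 11 (2004).
9. T. Budd. The peeling process of infinite Boltzmann planar maps. *Electron. J. Combin.* 23 (2016).
10. N. Curien. *Peeling Random Planar Maps.* Lecture Notes in Math. 2335, Springer (2023).
11. N. Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. *Ann. Sci. Éc. Norm. Supér.* 52 (2019).
12. L. E. Dubins. Rises and upcrossings of nonnegative martingales. *Illinois J. Math.* 6 (1962).
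13. P. Flajolet and R. Sedgewick. *Analytic Combinatorics.* Cambridge Univ. Press (2009).
14. S. Janson and S. Ö. Stefánsson. Scaling limits of random planar maps with a unique large face. *Ann. Probab.* 43 (2015).
15. V. A. Kazakov. Ising model on a dynamical planar random lattice: exact solution. *Phys. Lett. A* 119 (1986).
16. V. A. Kazakov, M. Staudacher and T. Wynter. Exact solution of discrete two-dimensional $R^2$ gravity. *Nuclear Phys. B* 471 (1996).
17. J.-F. Le Gall. Uniqueness and universality of the Brownian map. *Ann. Probab.* 41 (2013).
18. J.-F. Le Gall and F. Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. *Geom. Funct. Anal.* 18 (2008).
19. T. Lehéricy. First-passage percolation in random planar maps and Tutte's bijection. *Electron. J. Probab.* 27 (2022).
20. V. A. Malyshev. Dynamical triangulation models with matter: high temperature region. *Comm. Math. Phys.* 226 (2002).
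21. J.-F. Marckert and G. Miermont. Invariance principles for random bipartite planar maps. *Ann. Probab.* 35 (2007).
22. C. Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. *Ann. H. Lebesgue* 5 (2022).
23. G. Miermont. Invariance principles for spatial multitype Galton–Watson trees. *Ann. Inst. Henri Poincaré Probab. Stat.* 44 (2008).
24. G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. *Acta Math.* 210 (2013).
25. F. Spitzer. *Principles of Random Walk*, 2nd ed. Springer (1976).
26. B. Stufler. Non-bijective scaling limits and phase transitions of planar maps. arXiv:2608.21063.
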